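\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}[proposition]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Pc}{\mathcal{P}_c}
\newcommand{\Pe}{\mathcal{P}_e}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Additive Prices for Independent Claims: Complex Zeros and Large Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Borel functionals of a distribution which are additive over independent sums, both for bounded random variables and for those with all exponential moments. Neither monotonicity nor continuity is assumed. In the bounded case, each such functional is, in a unique way, a linear combination of the minimum and the maximum plus a renormalized sum over the complex zeros of the moment generating function. The proof removes the zeros in order of height. The residual concentrates according to a large deviations principle, and we show that its price asymptotically depends only on the rate function. As a consequence, we prove the conjecture of Sandomirskiy and Tamuz that every Borel, support preserving endomorphism of the convolution semigroup of compactly supported laws is an exponential tilting.
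\end{abstract}

\maketitle

\section{Introduction}

This paper determines the ways to price random payoffs so that the prices of independent payoffs add. That is, we look for all Borel maps $\Phi$ from distributions to the reals such that
\begin{equation}\label{eq:add}
\Phi(X+\tilde X)=\Phi(X)+\Phi(\tilde X)\qquad\text{for independent }X,\tilde X.
\end{equation}
We treat bounded claims, and claims with exponential moments of every order. On both domains the familiar solutions, built from the cumulant generating function $\Lambda_X$ on the real line, are a small part of the answer. The general solution attaches a price to each complex zero of the moment generating function $M_X$.

Additivity has been a basic requirement on insurance premiums since Borch \cite{Borch}, who met it with linear combinations of cumulants. Other solutions are the exponential premiums $\Lambda_X(a)/a$, see \cite{Gerber}, and the mixtures of Esscher premiums $\dot\Lambda_X(a)$, see \cite{GG}. In probability, \eqref{eq:add} is the problem of finding the real homomorphisms of a convolution semigroup \cite{RSz}.

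Complete answers are known in two situations. In the first, the domain contains heavy tails. A theorem of Hal\'asz excludes non-zero continuous solutions on the set of all laws, and Mattner \cite{Mattner1,Mattner2} proved that on laws with all moments the continuous solutions are the finite linear combinations of cumulants. In the second, an order axiom is imposed. Answering a question in \cite{GKLT}, Mu, Pomatto, Strack and Tamuz \cite{MPST} showed, on our two domains, that the solutions which respect stochastic dominance are the mixtures of exponential premiums. See \cite{FMT} for heavier tails and \cite{Whitmeyer} for the convex order. Without an order axiom we know of no earlier classification on either domain, even for continuous $\Phi$.

A related question is raised by Sandomirskiy and Tamuz \cite{ST}. They prove that exponential tiltings are the only support preserving endomorphisms of the finitely supported laws on $\mathbb Q$. They conjecture that the same is true of measurable endomorphisms of the compactly supported laws on $\R$.

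Our approach comes from Robertson and Spiliopoulos \cite{RS}. They split a claim into a part with a known price and a residual which vanishes according to a large deviations principle (LDP). The residual may affect the limiting exponential indifference price, but its effect can be read from the rate function. We show that a principle of this kind holds for \emph{every} Borel solution of \eqref{eq:add}.

Here is the argument in outline. Let $X$ be bounded, with midrange $m(X)$ and range $\ell(X)$, and let $Z_T(X)$ list the zeros of $M_X$ with $0<\im z\le T$. Dividing out these zeros and their conjugates leaves the moment generating function of a claim $Y_T$, and
\[
\Phi(X)=\Sigma_T(X)+\Phi(Y_T);\qquad \Sigma_T(X)=\sum_{z\in Z_T(X)}f(z),
\]
for a function $f$ depending only on $\Phi$. As $T\uparrow\infty$, the residual satisfies an LDP with scaling $T$ and rate function
\begin{equation}\label{eq:rate}
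I(y)=-\frac{\ell}{\pi}\log\cos\frac{\pi(y-m)}{\ell}\quad\text{if }|y-m|<\frac\ell2;\qquad I(y)=\infty\quad\text{otherwise}.
\end{equation}
Since $\Phi$ need not be continuous, the residual cannot be replaced by its limit $m$. Our central result, Proposition \ref{prop:limit}, says that two residuals with the same rate function nevertheless have asymptotically equal prices. Comparing $X$ with a fair coin $\xi=\pm1/2$ then gives the classification in Proposition \ref{prop:main}:
\begin{equation}\label{eq:main}
\Phi(X)=\alpha\, m(X)+\beta\,\ell(X)+\lim_{T\uparrow\infty}\big(\Sigma_T(X)-\ell(X)\Sigma_T(\xi)\big).
\end{equation}

The conjecture of \cite{ST} follows in Proposition \ref{prop:ST}. We also obtain analogues of the cumulants of every real degree $p>1$, and continuous additive premiums between the mean and the maximum which are not Esscher mixtures. For claims with all exponential moments, Proposition \ref{prop:exp} describes all solutions by explicit support and decay conditions.

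Several tools are borrowed. That $Y_T$ is a random variable rests on a theorem about polynomials from \cite{BDPW}. Adding an independent variable to make a signed measure positive is a device of \cite{RSz}, used in \cite{Mattner1,PST,MPST}, and passing to quadratic factors is a step in \cite{ST}. Our saddle point proof of positivity is in the spirit of \cite{BE}, and Lemma \ref{lem:baire} is a form of a theorem of Christensen \cite{Christensen}.

Section \ref{S:fixed} sets up the decomposition of a fixed claim. Section \ref{S:limit} lets $T\uparrow\infty$ and proves \eqref{eq:main}. Applications and examples occupy Section \ref{S:apps}, and unbounded claims Section \ref{S:exp}. The longer proofs are collected in the appendices.

\section{The Framework for a Fixed Claim}\label{S:fixed}

Let $\Pc$ be the set of compactly supported laws on $\R$, and $\Pe$ the set of laws for which $M_X(w)=\E[e^{wX}]$ is entire. Both carry the Borel $\sigma$-algebra of weak convergence. We identify a claim with its law, write $\Lambda_X=\log M_X$ on $\R$, and denote derivatives on $\R$ by dots. For $X\in\Pc$ set
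\[
m(X)=\tfrac12(\max X+\min X);\qquad \ell(X)=\max X-\min X,
\]
where the extrema are those of the support. The following is in force until Section \ref{S:exp}.

\begin{assumption}\label{ass}
$\Phi:\Pc\to\R$ is Borel and satisfies \eqref{eq:add}.
\end{assumption}

The statements of this section are proved in Appendix \ref{A:fixed}.

\subsection{Removing Zeros}
Let $\Hh$ be the open upper half-plane, and call $\im z$ the height of $z$. For $T\ge0$, let $Z_T(X)$ list, with multiplicity, the zeros of $M_X$ in $\Hh$ of height at most $T$. The list of all zeros in $\Hh$ is $Z(X)$. Set
\[
q_z(w)=\Big(1-\frac wz\Big)\Big(1-\frac w{\bar z}\Big);\qquad P_T=\prod_{z\in Z_T(X)}q_z.
\]

\begin{proposition}\label{prop:residual}
There is an absolute constant $C$ such that $\#Z_T(X)\le C\ell(X)T$ for all $X\in\Pc$ and $T\geq0$. Furthermore, $M_X=P_TM_{Y_T}$ for a claim $Y_T=Y_T(X)\in\Pc$ with the same minimum and maximum as $X$.
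\end{proposition}

\subsection{The Price of a Zero}
For $z=x+iy\in\Hh$, let $B_z$ take the values $0$ and $\pi/y$ with probabilities proportional to $1$ and $e^{-\pi x/y}$. Let $\hat B_z$ have density proportional to $e^{-xs}\sin(ys)$ on $[0,\pi/y]$. Direct integration gives $M_{B_z}=q_zM_{\hat B_z}$. We define the \emph{zero price} of $\Phi$ as the Borel function
\begin{equation}\label{eq:f}
f(z)=\Phi(B_z)-\Phi(\hat B_z).
\end{equation}

\begin{lemma}\label{lem:basic}
Let Assumption \ref{ass} hold. Then
\begin{enumerate}[(1)]
\item If $M_X=q_{z_1}\cdots q_{z_n}M_Y$, then $\Phi(X)=\sum_kf(z_k)+\Phi(Y)$.
\item There are $C,\delta>0$ such that $|\Phi(X)|\le C\|X\|_\infty$ whenever $\|X\|_\infty\le\delta$. In particular, $\Phi$ is linear on constants and $f(z)=O(1/\im z)$ as $\im z\to\infty$.
\end{enumerate}
\end{lemma}

\begin{example}\label{ex:classical}
The zero price of the $n^{th}$ cumulant is $-2(n-1)!\re z^{-n}$. That of $\Lambda_X(a)/a$ is $(2/a)\log|1-a/z|$, that of $\dot\Lambda_X(a)$ is $2\re(a-z)^{-1}$, and that of $\min X$ or $\max X$ is $0$. All these functions are harmonic on $\Hh$.
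\end{example}

\section{Limiting Prices, Large Deviations and the Classification}\label{S:limit}

We first identify the large deviations of the residual. Set
\[
\nu_T=\frac1T\sum_{z\in Z(X)}\delta_{z/T}.
\]
Part (1) below is a version of the classical Cartwright--Levinson theorem \cite{Levin}. The proof of all three parts is in Appendix \ref{A:ldp}.

\begin{proposition}\label{prop:ldp}
Let $X\in\Pc$ have $m(X)=0$ and $\ell=\ell(X)>0$. As $T\uparrow\infty$,
\begin{enumerate}[(1)]
\item $\nu_T$ converges vaguely on $\mathbb C$ to $\ell/(2\pi)$ times length on the positive imaginary axis.
\item $T(\log M_{Y_T})''(Tw)\to \ell/(\pi(1+w^2))$ locally uniformly on $|\im w|<1$.
\item $\dot\Lambda_{Y_T}(T\lambda)\to(\ell/\pi)\arctan\lambda$ locally uniformly on $\R$, and $Y_T$ satisfies the LDP with scaling $T$ and rate function \eqref{eq:rate}.
\end{enumerate}
\end{proposition}

Thus two claims have residuals with the same rate function exactly when they have the same minimum and maximum. In the limit, no Borel additive price distinguishes such residuals.

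\begin{proposition}\label{prop:limit}
Let Assumption \ref{ass} hold. If $X,\tilde X\in\Pc$ have the same minimum and the same maximum, then
\[
\lim_{T\uparrow\infty}\big(\Phi(Y_T(X))-\Phi(Y_T(\tilde X))\big)=0.
\]
\end{proposition}

The proof, in Appendix \ref{A:limit}, cuts $\Hh$ into horizontal bands and takes, in each band, either the zeros of $M_X$ or those of $M_{\tilde X}$. By Proposition \ref{prop:ldp}, a switch at a great height can be repaired by adding a very small independent claim. A single bounded claim then repairs all the hybrids at once. Their prices define a Borel, finitely additive function of the set of bands, and such a function must vanish along tails.

We can now state the classification. Recall that $\xi=\pm1/2$ with equal probabilities, so that $Z(\xi)=\{i\pi,3i\pi,5i\pi,\dots\}$.

\begin{proposition}\label{prop:main}
A map $\Phi:\Pc\to\R$ is Borel and additive if and only if there are $\alpha,\beta\in\R$ and a Borel function $f:\Hh\to\R$ such that, for every $X\in\Pc$, the limit in \eqref{eq:main} exists and \eqref{eq:main} holds. The triple is unique: $\alpha=\Phi(1)$, $\beta=\Phi(\xi)$, and $f$ is given by \eqref{eq:f}.
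\end{proposition}

\begin{proof}
Let Assumption \ref{ass} hold and define $\alpha,\beta,f$ as stated. For $\ell\ge0$ set $\gamma_\ell(T)=\Phi(Y_T(\ell\xi))$. Proposition \ref{prop:limit} gives
\begin{equation}\label{eq:gamma}
\Phi(Y_T(X))=\alpha\,m(X)+\gamma_{\ell(X)}(T)+o(1).
\end{equation}
The residual of an independent sum is the independent sum of the residuals. Hence $\gamma_{\ell+\ell'}=\gamma_\ell+\gamma_{\ell'}+o(1)$, and $\gamma_r=r\gamma_1+o(1)$ for rational $r\geq0$. By Lemma \ref{lem:basic}(2), $\sup_T|\gamma_\ell(T)|\le C\ell$ for small $\ell$. In particular, $\gamma_1$ is bounded for large $T$. Writing $\gamma_\ell=r\gamma_1+\gamma_{\ell-r}+o(1)$ and letting $r\uparrow\ell$ through the rationals, we get $\gamma_\ell=\ell\gamma_1+o(1)$ for every $\ell$. By Lemma \ref{lem:basic}(1), $\Phi(Y_T(X))=\Phi(X)-\Sigma_T(X)$ and $\gamma_1(T)=\beta-\Sigma_T(\xi)$. Substituting in \eqref{eq:gamma} gives \eqref{eq:main}.

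Conversely, $m$, $\ell$ and $\Sigma_T$ are additive, and $m,\ell$ are Borel. The map $X\mapsto M_X$ is Borel into the space of entire functions, and by Hurwitz's theorem the zero counting measure depends vaguely continuously on $M_X$. So $\Sigma_T$ is Borel, and \eqref{eq:main} defines a Borel additive map. Uniqueness follows on evaluating \eqref{eq:main} at $1$, $\xi$, $B_z$ and $\hat B_z$.
\end{proof}

\begin{remark}\label{rem:growth}
The functions $f$ which occur are characterized by the existence of the limit, and we do not have an equivalent growth condition. The bound $f(z)=O(1/\im z)$ is necessary. A sufficient condition is $|f(z)|\le h(\im z)$ at large heights, with $h$ decreasing and integrable. Indeed, Proposition \ref{prop:residual} then bounds the sum of $|f|$ over the zeros above a large height $T$ by $C\ell(X)\big(Th(T)+\int_T^\infty h\big)$. In particular, below any fixed height $f$ is an arbitrary Borel function.
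\end{remark}

\section{Applications and Examples}\label{S:apps}

\subsection{The Conjecture of Sandomirskiy and Tamuz}
Let $\mathcal P_{\mathbb Q}$ denote the finitely supported laws on $\mathbb Q$. Although $\Phi$ may be very discontinuous, these laws determine it.

\begin{lemma}\label{lem:Q}
Let Assumption \ref{ass} hold. If $\Phi$ vanishes on $\mathcal P_{\mathbb Q}$, then $\Phi=0$.
\end{lemma}

\begin{proof}
Fix $z=x+iy\in\Hh$ and an integer $N>y/\pi$. Let $U_N$ have density proportional to $e^{-xs}\sin(y\min\{s,2/N-s\})$ on $[0,2/N]$. Integration gives
\[
q_z(w)M_{U_N}(w)=p(e^{w/N});\qquad p(u)=\frac{(u-e^{z/N})(u-e^{\bar z/N})}{|1-e^{z/N}|^2}.
\]
By a lemma of Poincar\'e (see \cite{ST}), a polynomial which is positive on $(0,\infty)$ is a quotient of two polynomials with non-negative coefficients. Hence $M_V=q_zM_{U_N}M_{V'}$ for some $V,V'\in\mathcal P_{\mathbb Q}$. Lemma \ref{lem:basic} gives $f(z)=-\Phi(U_N)\to0$ as $N\uparrow\infty$. So $f=0$. Also $\alpha=\beta=0$, and Proposition \ref{prop:main} applies.
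\end{proof}

\begin{proposition}\label{prop:ST}
Let $\Theta:\Pc\to\Pc$ be Borel, with $\Theta(\mu*\mu')=\Theta(\mu)*\Theta(\mu')$. Assume that $\Theta(\mu)$ and $\mu$ have the same support for all $\mu\in\mathcal P_{\mathbb Q}$. Then there is $\theta\in\R$ such that
\[
\Theta(\mu)(dx)=\frac{e^{\theta x}\mu(dx)}{\int e^{\theta s}\mu(ds)};\qquad\mu\in\Pc.
\]
\end{proposition}

\begin{proof}
The main theorem of \cite{ST} states that every support preserving endomorphism of $\mathcal P_{\mathbb Q}$ has this form. This provides $\theta$. For each $\lambda\in\R$, the map $X\mapsto\Lambda_{\Theta(X)}(\lambda)-\Lambda_X(\lambda+\theta)+\Lambda_X(\theta)$ is Borel, additive and zero on $\mathcal P_{\mathbb Q}$. By Lemma \ref{lem:Q} it is identically zero.
\end{proof}

The hypothesis holds whether $\Theta$ is required to preserve topological supports or measure classes. A companion conjecture in \cite{ST} concerns maps defined only on the finitely supported laws on $\R$, and we do not address it.

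\subsection{Continuous Prices}
Let $\mathcal P_L$ be the set of laws on $[-L,L]$. Call $\Phi$ continuous if it is weakly continuous on each $\mathcal P_L$. In this case no renormalization is needed.

\begin{proposition}\label{prop:cont}
A map $\Phi:\Pc\to\R$ is additive and continuous if and only if
\[
\Phi(X)=\alpha\,\E[X]+\lim_{T\uparrow\infty}\sum_{z\in Z_T(X)}f_0(z),
\]
where $f_0$ is continuous on $\Hh$, $f_0(x+iy)\to0$ as $|x|\to\infty$ locally uniformly in $y>0$, and the limit is uniform on each $\mathcal P_L$.
\end{proposition}

\begin{proof}
Given $\Phi$, let $f_0$ be the zero price of the translation invariant map $\Psi=\Phi-\Phi(1)\E$. It is continuous. It has the stated limit because $B_z$ and $\hat B_z$ concentrate at an endpoint as $|x|\to\infty$. Lemma \ref{lem:local}(2), with $a=0$ and $r=T$, gives $\mathrm{Var}[Y_T]\le C\ell(X)/T$. Therefore $\Psi(Y_T)=\Psi(Y_T-\E[Y_T])\to0$ uniformly on $\mathcal P_L$, and Lemma \ref{lem:basic}(1) gives the formula.

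Conversely, let $X_n\to X$ in $\mathcal P_L$, and let $T$ not be the height of a zero of $M_X$. By Proposition \ref{prop:residual}, the lists $Z_T(X_n)$ have bounded length and heights bounded away from $0$. By Hurwitz's theorem they converge to $Z_T(X)$, apart from points with $|\re z|\to\infty$. So the partial sums converge, and uniformity gives $\Phi(X_n)\to\Phi(X)$.
\end{proof}

\begin{example}[Cumulants of real degree]
For $p>1$, the Borel additive maps with $\Phi(tX)=t^p\Phi(X)$ for all $t>0$ are exactly
\[
\Phi(X)=\sum_{z\in Z(X)}(\im z)^{-p}\,k\Big(\frac{\re z}{\im z}\Big);\qquad k\text{ bounded and Borel}.
\]
Such sums converge by Remark \ref{rem:growth}. Conversely, \eqref{eq:f} gives $f(z/t)=t^pf(z)$, so $f$ has the displayed form, with $k$ bounded by Lemma \ref{lem:basic}(2). By Proposition \ref{prop:main}, the difference between $\Phi$ and the sum is a combination of $m$ and $\ell$. It is homogeneous of degrees $1$ and $p$, hence zero. By Proposition \ref{prop:cont}, $\Phi$ is continuous precisely when $k\in C_0(\R)$.
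\end{example}

\begin{example}[Premiums which are not Esscher mixtures]
Let $f_0\not\equiv0$ be continuous with compact support in $\Hh$, and $0\le f_0(z)\le4(\re z)^+/|z|^2$. Then $\Phi(X)=\E[X]+\sum_{z\in Z(X)}f_0(z)$ is additive and continuous, and
\[
\E[X]\le\Phi(X)\le\max X.
\]
For the upper bound, note that $M_X(w)e^{-w\max X}$ is bounded by $1$ on $\re w>0$. At $\lambda>0$ it is therefore at most $\prod|(\lambda-z)/(\lambda+\bar z)|^2$, the product being over the zeros with $f_0(z)>0$. Now compare derivatives at $\lambda=0$. The zero price of $\Phi$ is not harmonic. By Example \ref{ex:classical}, $\Phi$ is not a mixture of Esscher or exponential premiums, even with a finite signed mixing measure.
\end{example}

\section{On Claims with All Exponential Moments}\label{S:exp}

On $\Pe$ the solutions are fewer, and can be described with no convergence hypothesis. Write $dA$ for area measure. The proof is in Appendix \ref{A:exp}.

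\begin{proposition}\label{prop:exp}
A map $\Phi:\Pe\to\R$ is Borel and additive if and only if
\begin{equation}\label{eq:exp}
\Phi(X)=\sum_{z\in Z(X)}f(z)+\int_{\mathbb C}g\log|M_X|\,dA
\end{equation}
for Borel functions $f:\Hh\to\R$ and $g:\mathbb C\to\R$ such that, for some $R,C,\eps>0$,
\begin{enumerate}[(1)]
\item $f$ and $g$ vanish where $|\re z|\ge R$;
\item $|g(z)|\le Ce^{-\eps|\im z|}$ everywhere, and $|f(z)|\le Ce^{-\eps\im z}$ for $\im z\ge R$.
\end{enumerate}
The sum and the integral converge absolutely.
\end{proposition}

Here the pair $(f,g)$ is not unique, and $f$ need not be the zero price.

\appendix

\section{Proofs from Section \ref{S:fixed}}\label{A:fixed}

Throughout the appendices, $c$ and $C$ are positive constants which may change from line to line. For $F$ positive on $\R$, write
\[
\Delta F(a,t)=\log|F(a+it)|-\log F(a);\qquad a,t\in\R.
\]
An entire function $F$, real on $\R$ with $F(0)=1$, is a \emph{ridge function} if $|F(a+it)|\le F(a)$ for all $a,t$. Moment generating functions in $\Pe$ are examples. A ridge function is positive on $\R$. Its logarithm is convex there, since $t=0$ maximizes $\Delta F(a,\cdot)$.

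\begin{proof}[Proof of Proposition \ref{prop:residual}]
Apply Lemma \ref{lem:local}(1) with $r=4T$ at the points of $T\mathbb Z$, and add. For $\rho\ge0$ this gives
\begin{equation}\label{eq:count}
\#\{z\in Z_T(X):|\re z|\ge\rho\}\le CT\int_{|s|\ge\rho-5T}\ddot\Lambda_X(s)\,ds.
\end{equation}
As $\int_\R\ddot\Lambda_X=\ell(X)$, the first claim follows.

We use the main theorem of \cite{BDPW}: if $\prod_j(1-u/u_j)$ is a polynomial with non-negative coefficients and $t\geq0$, then so is the product over those $j$ with $|\mathrm{Arg}\,u_j|>t$.

Increasing $T$ slightly, assume that no zero of $M_X$ has height $T$. For an integer $N>T/\pi$ let $X_N=\lfloor NX\rfloor/N$. Up to an exponential factor, $M_{X_N}(w)$ is a polynomial in $e^{w/N}$ with non-negative coefficients and non-zero constant term. The theorem, with $t=T/N$, gives
\[
M_{X_N}(w)=M_{V_N}(w)\prod_{z\in Z_T(X_N)}q_{z^*}\big(N(e^{w/N}-1)\big);\qquad z^*=N(e^{z/N}-1).
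\]
Here $V_N$ is a claim with values in $[\min X_N,\max X_N]$, and $M_{V_N}$ has no zeros in $|\im w|\le T$.

The number of factors is bounded. Along a subsequence it is constant, $V_N$ converges weakly to some $V\in\Pc$, and each $z$ either converges or has $|\re z|\to\infty$. In the first case the limit is a zero of $M_X$ of height less than $T$, and $z^*$ has the same limit. In the second, $|z^*|\ge\frac12\min\{N,|\re z|\}\to\infty$ and the factor tends to $1$. Thus $M_X=PM_V$, where $P$ is a product of factors $q_z$ with $\im z<T$. By Hurwitz's theorem $M_V$ has no zeros in $|\im w|<T$, so $P=P_T$. Lastly, $\max X$ and $\min X$ are the limits of $\Lambda_X(\lambda)/\lambda$ as $\lambda\to\pm\infty$, and a polynomial factor does not affect them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
In (1), the independent sums $X+\sum_k\hat B_{z_k}$ and $Y+\sum_kB_{z_k}$ have the same law.

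For (2), let $X_n$ be independent with $\|X_n\|_\infty\le2^{-n}$. The map $A\mapsto\Phi(\sum_{n\in A}X_n)$ is Borel and finitely additive on $2^\N$, so $\Phi(X_n)\to0$ by Lemma \ref{lem:baire}. As the sequence was arbitrary, there is $\delta>0$ with $|\Phi(X)|\le1$ for $\|X\|_\infty\le\delta$. Applying this to the sum of $\lfloor\delta/\|X\|_\infty\rfloor$ independent copies of $X\neq0$ gives $|\Phi(X)|\le2\|X\|_\infty/\delta$.
\end{proof}

\section{Proof of Proposition \ref{prop:ldp}}\label{A:ldp}

We recall \cite[Theorem 4.1.9]{Hormander}. Let $u_n$ be subharmonic on $\mathbb C$ and locally uniformly bounded above. Either $u_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic function. If $u_n\to u$ in distributions with $u$ subharmonic, then
\begin{equation}\label{eq:hartogs}
\limsup_{n\uparrow\infty}\sup_K(u_n-\varphi)\le\sup_K(u-\varphi);\qquad K\text{ compact},\ \varphi\text{ continuous}.
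\end{equation}

The functions $u_T(w)=T^{-1}\log|M_X(Tw)|$ are subharmonic and at most $\ell|\re w|/2$, and $u_T(\pm1)\to\ell/2$. By \eqref{eq:hartogs}, any subsequential limit satisfies $u\le\ell|\re w|/2$ with equality at $\pm1$. The maximum principle in the right and left half-planes gives equality throughout. Hence
\begin{equation}\label{eq:uT}
u_T\to\ell|\re w|/2\quad\text{in }L^1_{loc}.
\end{equation}
The Riesz measures therefore converge vaguely to $\ell/(2\pi)$ times length on $i\R$. This limit does not charge $\R$, and (1) follows.

Since $M_{Y_T}$ has exponential type, Hadamard's factorization gives
\[
T(\log M_{Y_T})''(Tw)=-\int_{\im\zeta>1}\big((w-\zeta)^{-2}+(w-\bar\zeta)^{-2}\big)\,\nu_T(d\zeta).
\]
By Proposition \ref{prop:residual},
\begin{equation}\label{eq:linear}
\nu_T(|\zeta|\le r)\le C\ell r;\qquad r>0,
\end{equation}
so the tails of the integral are uniformly small. By (1), the limit is
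\[
-\frac{\ell}{2\pi}\int_1^\infty\big((w-is)^{-2}+(w+is)^{-2}\big)\,ds=\frac{\ell}{\pi(1+w^2)},
\]
which is (2). Integrating, $\dot\Lambda_{Y_T}(T\lambda)-\dot\Lambda_{Y_T}(0)\to(\ell/\pi)\arctan\lambda$. Since $|\dot\Lambda_{Y_T}|\le\ell/2$, letting $\lambda\to\pm\infty$ forces $\dot\Lambda_{Y_T}(0)\to0$. A second integration gives, locally uniformly,
\begin{equation}\label{eq:Gamma}
\frac1T\Lambda_{Y_T}(T\lambda)\to\frac\ell\pi\Big(\lambda\arctan\lambda-\frac12\log(1+\lambda^2)\Big).
\end{equation}
The limit is finite and differentiable on $\R$, with Legendre transform \eqref{eq:rate}. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} yields the LDP.\qed

\section{Proof of Proposition \ref{prop:limit}}\label{A:limit}

We may assume that $X$ and $\tilde X$ have midrange $0$ and range $\ell>0$. Objects attached to $\tilde X$ carry a tilde. The first step shows that one switch of zeros is cheap.

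\begin{lemma}\label{lem:switch}
Let $H=RM_{Y_S}$, where $S\ge0$ and $R$ is a finite product of factors $q_z$. For $T>S$ set
\[
H_T=H\,\frac{M_{\tilde Y_T}}{M_{Y_T}}=R\,\frac{P_T}{P_S}\,M_{\tilde Y_T}.
\]
For each $\eps>0$ and all large $T$ there is a claim $W$ with $\|W\|_\infty\le\eps$ such that $\Delta H_T\le(\Delta H)^+-\Delta M_W$ on $\R^2$.
\end{lemma}

\begin{proof}
For $x\in\R$ and $y>0$ define
\[
L_{x,y}(a,t)=\log\Big(1+\frac{t^2}{y^2+(a-x)^2}\Big).
\]
Let $U$ have density proportional to $e^{-xu}$ on $[-1/y,1/y]$. With $s=(a-x)/y$, $\tau=t/y$ and $\theta=(s/\sinh s)^2$, we have
\[
e^{-2\Delta M_U(a,t)}-1=\frac{\tau^2-\theta\sin^2\tau}{s^2+\theta\sin^2\tau}\ge\frac{c\tau^2}{1+s^2}.
\]
Indeed, with $\sigma=\min\{1,s^2\}+\min\{1,\tau^2\}$, the numerator is at least $\max\{(1-\theta)\tau^2,\tau^2-\sin^2\tau\}\ge c\tau^2\sigma$, and the denominator is at most $(1+s^2)\sigma$. Thus $-\Delta M_U\ge cL_{x,y}$.

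Define the \emph{cost} of a finite sum $\sum_jn_jL_{x_j,y_j}$, with all $n_j\ge1$, to be $\sum_jn_j/y_j$. Adding independent variables like $U$, we see that the sum is at most $-\Delta M_W$ for some $W$ with $\|W\|_\infty$ at most $C$ times the cost. Fix $\kappa\ge24$. It suffices to bound $\Delta H_T-(\Delta H)^+$ by a sum of cost $C/\kappa+o(1)$ as $T\uparrow\infty$, with $C$ independent of $\kappa$. We treat three regimes and add the resulting sums.

\smallskip
\noindent(Regime 1: $|a|\le\kappa T$, $|t|\le T/2$.) Here $\Delta H_T=\Delta H+\Delta M_{\tilde Y_T}-\Delta M_{Y_T}$. The limit in Proposition \ref{prop:ldp}(2) is the same for both claims. By Taylor's formula, the last difference is therefore $o(T)\,t^2/T^2$, uniformly. This is at most $(1+o(T))L_{0,T}$, which has cost $o(1)$.

\smallskip
\noindent(Regime 2: $|a|\le\kappa T$, $|t|\ge T/2$.) Set
\[
h_T(w)=\frac1T\log|P_TM_{\tilde Y_T}|(Tw)=\tilde u_T(w)+d_T(w);\qquad d_T(w)=\int_{\im\zeta\le1}\log|q_\zeta(w)|\,(\nu_T-\tilde\nu_T)(d\zeta).
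\]
On $\R$ we have $\log(P_TM_{\tilde Y_T})=\Lambda_X-\Lambda_{Y_T}+\Lambda_{\tilde Y_T}$. So \eqref{eq:Gamma} gives $h_T(\lambda)\to\ell|\lambda|/2$ uniformly on $[-\kappa,\kappa]$.

Taking $\rho=6T$ in \eqref{eq:count} shows
\begin{equation}\label{eq:remote}
\#\{z\in Z_T(X):|\re z|>6T\}=o(T),
\end{equation}
and likewise for $\tilde X$. Hence, on the strip $0\le\im\zeta\le1$, the measures $\nu_T$ and $\tilde\nu_T$ converge weakly to the same limit. In view of \eqref{eq:linear}, the integral of $k$ against $\nu_T-\tilde\nu_T$ over the strip tends to $0$, uniformly over any family of functions $k$ which is locally equicontinuous away from $0$ and dominated by a multiple of $1+\log^+(1/|\zeta|)$. We use this twice.

First take $k(\zeta)=\log|q_\zeta(w)|/\log(1+(\im w)^2)$, for $|\re w|\le\kappa$ and $|\im w|\ge2$. This family qualifies because $|\zeta-w|\ge1$, so that
\[
\big|\log|1-w/\zeta|\big|\le\log(1+|w|)+\log^+(1/|\zeta|),
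\]
and the same holds for $\bar\zeta$. As $\tilde u_T\le\ell|\re w|/2$, we obtain for these $w$, uniformly,
\begin{equation}\label{eq:hT}
h_T(w)\le\ell|\re w|/2+o(1)\log(1+(\im w)^2).
\end{equation}
Next take $k(\zeta)=\int\chi\log|q_\zeta|\,dA$ for a test function $\chi$. This gives $d_T\to0$ in distributions, so $h_T\to\ell|\re w|/2$ in distributions by \eqref{eq:uT}. The $h_T$ are subharmonic. They are locally uniformly bounded above, by \eqref{eq:linear}, the bound on $\#Z_T$, and $|q_\zeta(w)|\le(1+|w/\zeta|)^2$. Thus \eqref{eq:hartogs} extends \eqref{eq:hT} to $1/2\le|\im w|\le2$.

It follows that $\Delta(P_TM_{\tilde Y_T})\le o(T)\log(1+t^2/T^2)$ in this regime. The fixed rational function $R/P_S$ contributes $O(\log|t|)$, which obeys the same bound. Since $\log(1+t^2/T^2)\le(1+\kappa^2)L_{0,T}$, the cost is again $o(1)$.

\smallskip
\noindent(Regime 3: $|a|\ge\kappa T$.) Call a point of height at most $T$ central if $|\re z|\le6T$, and remote otherwise. We have
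\[
\Delta q_z(a,t)=\log\big|1+t^2/(z-a)^2\big|.
\]
For central $z$, $\re(z-a)^{-2}\ge0$ and $|z-a|\ge3|a|/4$, so $0\le\Delta q_z\le\log(1+t^2/|z-a|^2)\le4L_{0,\kappa T}$. For large $T$ the zeros of $R$ and $P_S$ in $\Hh$ are central. As $\Delta M_{\tilde Y_T}\le0$, we get
\[
\Delta H_T\le\Delta P_T+CJ;\qquad J=TL_{0,\kappa T}+\sum_{z\in Z_T(X)\text{ remote}}L_{\re z,T}.
\]
By \eqref{eq:remote}, $J$ has cost $1/\kappa+o(1)$. Since $\#Z_T(X)\le CT$, we also have
\begin{equation}\label{eq:J}
\sum_{z\in Z_T(X)}\log\Big(1+\frac{t^2}{T^2+|z-a|^2}\Big)\le CJ(a,t).
\end{equation}
If $|z-a|\ge T$ for all $z\in Z_T(X)$, this gives $\Delta P_T\le CJ$.

Otherwise, $a$ is within $T/2$ of a point $x$ of the set
\[
\mathcal X=\{x\in T\mathbb Z:\ |x|\ge(\kappa-1)T,\ |x-\re z|\le2T\text{ for some remote }z\in Z_T(X)\},
\]
which has $o(T)$ elements. Put $n_x=1+T\big(\dot\Lambda_{Y_T}(x+2T)-\dot\Lambda_{Y_T}(x-2T)\big)$. By Proposition \ref{prop:ldp}(3), the cost of $\sum_{x\in\mathcal X}n_xL_{x,T}$ is at most
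\[
o(1)+4\int_{|s|\ge(\kappa-3)T}\ddot\Lambda_{Y_T}(s)\,ds=4\ell\Big(1-\frac2\pi\arctan(\kappa-3)\Big)+o(1)\le\frac C\kappa+o(1).
\]
It remains to show $\Delta P_T\le Cn_xL_{x,T}+CJ$. As $M_{Y_T}$ has no zeros in $|w-a|<T$, Lemma \ref{lem:local}(2) gives
\begin{equation}\label{eq:lowt}
\Delta P_T=\Delta M_X-\Delta M_{Y_T}\le-\Delta M_{Y_T}\le Cn_xt^2/T^2;\qquad|t|\le T/2,
\end{equation}
which settles these $t$. For $|t|>T/2$ and complex $v\neq0$ we use
\[
\log\Big|1+\frac{t^2}{v^2}\Big|\le\frac2T\int_0^{T/2}\log\Big|1+\frac{s^2}{v^2}\Big|\,ds+C\log\Big(1+\frac{t^2}{T^2+|v|^2}\Big).
\]
If $|v|\ge T$, this holds because the integrand is at least $-T^2/(2|v|^2)$. If $|v|<T$, it holds because $|v^2+t^2|\le T^2+t^2$, while the average of $\log|v^2+s^2|$ is at least $2\log T-C$. Sum over $v=z-a$ with $z\in Z_T(X)$. By \eqref{eq:J} and \eqref{eq:lowt}, $\Delta P_T\le Cn_x+CJ$. Since $L_{x,T}(a,t)\ge c$ for $|t|>T/2$, the proof is complete.
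\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
It suffices to show that every sequence of heights tending to infinity has a subsequence $T_1<T_2<\cdots$ along which the claim holds. Put $T_0=0$ and $\N=\{0,1,\dots\}$. For $A\subset\N$ let
\[
(Q_n^A,Y_n^A)=\begin{cases}(P_{T_{n+1}}/P_{T_n},\,Y_{T_n})&n\in A\\(\tilde P_{T_{n+1}}/\tilde P_{T_n},\,\tilde Y_{T_n})&n\notin A\end{cases};\qquad H_{A,n}=Q_0^A\cdots Q_{n-1}^AM_{Y_n^A}.
\]
Once $T_0,\dots,T_n$ are chosen, there are finitely many functions $H_{A,n}$. Each $H_{A,n+1}$ either equals $H_{A,n}$ or arises from it by the switch of Lemma \ref{lem:switch} at height $T_{n+1}$, possibly with $X$ and $\tilde X$ interchanged. Adding the finitely many claims supplied by that lemma, we can choose inductively $T_n$ and independent $W_n$, $n\geq1$, such that
\[
\|W_n\|_\infty\le2^{-n};\qquad\Delta H_{A,n}\le(\Delta H_{A,n-1})^+-\Delta M_{W_n}\quad\text{for all }A.
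\]
The residuals are uniformly bounded and tend to $0$ in probability. So we may also require $M_{Y_{T_n}}$ and $M_{\tilde Y_{T_n}}$ to be within $2^{-n}$ of $1$ on $|w|\le n$.

The ratio $H_{A,n}/H_{A,n-1}$ is $1$ or $(M_{Y_{T_n}}/M_{\tilde Y_{T_n}})^{\pm1}$. Therefore $H_{A,n}$ converges to an entire function $F_A$, locally uniformly in $w$ and uniformly in $A$. In particular, $F_A$ is continuous in $A\in2^\N$. The definitions give
\begin{equation}\label{eq:FA}
F_AF_B=F_{A\cup B}F_\emptyset\quad(A\cap B=\emptyset);\qquad F_\emptyset=M_{\tilde X};\qquad F_{[n,\infty)}=\tilde P_{T_n}M_{Y_{T_n}}.
\end{equation}

Let $W=\sum_nW_n$. As $\Delta H_{A,0}\le0$ and $\Delta M_{W_n}\le0$, induction gives $\Delta H_{A,n}\le-\Delta M_W$. So each $F_AM_W$ is a ridge function. Moreover,
\[
(F_AM_W)(F_{A^c}M_W)=M_XM_{\tilde X}M_W^2,
\]
which does not depend on $A$. Lemma \ref{lem:repair} thus provides a single $W'\in\Pc$ such that, for every $A$, we have $F_AM_WM_{W'}=M_{V_A}$ with $V_A\in\Pc$.

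The law of $V_A$ is weakly continuous in $A$. Hence $\mu(A)=\Phi(V_A)-\Phi(V_\emptyset)$ is Borel. By \eqref{eq:FA} it is finitely additive, and
\[
\mu([n,\infty))=\Phi(Y_{T_n})-\Phi(\tilde Y_{T_n}).
\]
This tends to $0$ by Lemma \ref{lem:baire}.
\end{proof}

\section{Proof of Proposition \ref{prop:exp}}\label{A:exp}

Let $\St_R=\{|\re w|<R\}$. Let $\Ee$ be the algebra of entire functions which are real on $\R$ and bounded on every $\St_R$. Let $\Ee_+$ consist of those $F\in\Ee$ which are positive on $\R$ with $F(0)=1$. The map $\zeta_R(w)=\tan(\pi w/(4R))$ takes $\St_R$ conformally onto the unit disc, and the ends of the strip to $\pm i$. For $F\in\Ee_+$ set
\[
N_R(F)=\sup_{\St_R}\log|F|;\qquad J_R(F)=\sum_{z\in\St_R,\,F(z)=0}\log\frac1{|\zeta_R(z)|},
\]
counting multiplicities.

\begin{lemma}\label{lem:strip}
Let $F\in\Ee_+$ and $R,\eps>0$. Then
\begin{enumerate}[(1)]
\item The sum of $e^{-\eps|\im z|}$ over the zeros of $F$ in $\St_R$ is finite, and so is $\int_{\St_R}\big|\log|F|\big|e^{-\eps|\im w|}dA$.
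\item There is a real polynomial $p$ with $p(0)=0$ and $\log|F|+\re p\circ\zeta_R\le J_R(F)+\eps$ on $\St_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R'=\max\{2R,\pi/\eps\}$. On $\St_R$, both $1-|\zeta_{R'}|$ and $|\zeta_{R'}'|^2$ are at least $ce^{-\eps|\im w|}$. The function $F\circ\zeta_{R'}^{-1}$ is bounded on the disc, so its zeros satisfy the Blaschke condition and its log-modulus is area integrable. This is (1).

The bounded function $F\circ\zeta_R^{-1}$ extends analytically across the circle away from $\pm i$. So the measure of its singular inner factor is carried by $\pm i$. A mass there would give $-\log|F(x+iy)|\ge ce^{\pi|y|/(2R)}-C$ on the upper or lower half of $\St_{R/2}$, contradicting (1). Hence the boundary function $v=\log|F\circ\zeta_R^{-1}|$ has mean $J_R(F)$. With $v(\pm i)=N_R(F)$, it is upper semi-continuous and even in the angle. So there is an even trigonometric polynomial $u\ge v$ with mean $\bar u\le J_R(F)+\eps$. Choose $p$ with $\re p=\bar u-u$ on the circle, and apply the maximum principle for bounded analytic functions.
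\end{proof}

\begin{lemma}\label{lem:background}
Let $\mathcal K\subset\Ee_+$ be uniformly bounded on each $\St_R$, and uniformly bounded away from $0$ on each compact real interval. Then there is $W\in\Pe$ such that $FM_W$ is a moment generating function for all $F\in\mathcal K$.
\end{lemma}

\begin{proof}
Fourier inversion on vertical lines gives $F(w)e^{w^2}=\int e^{ws}u_F(s)\,ds$, with $u_F$ real. Shifting the line shows $|u_F|\le U$ for a single function $U$ which decays faster than every exponential. Choose $1\ge\eta_0=\eta_1\ge\eta_2\ge\cdots>0$ with
\[
\eta_{j-1}\int U(s)e^{j|s|}s^2\,ds<\inf_{F\in\mathcal K,\,|a|\le j}F(a);\qquad j\ge1.
\]
Let $V$ be even, convex and $C^1$, with $\ddot V=\eta_j$ where $j-1<|\dot V|<j$, and with $\dot V$ strictly increasing onto $\R$. Then $e^{-V}$ has all exponential moments.

Fix $x$, put $a=\dot V(x)$, and let $j-1\le|a|<j$. Set $b(s)=V(x-s)-V(x)+as\ge0$. We have $\ddot V\le\eta_{j-1}$ within distance $1/\eta_{j-1}$ of $x$, so $\min\{1,b(s)\}\le\eta_{j-1}s^2$ for all $s$. Therefore
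\[
e^{V(x)}(u_F*e^{-V})(x)=\int u_F(s)e^{as-b(s)}\,ds\ge F(a)e^{a^2}-\eta_{j-1}\int U(s)e^{j|s|}s^2\,ds>0.
\]
Take for $W$ the independent sum of an $N(0,2)$ variable and one with density proportional to $e^{-V}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
By Lemma \ref{lem:strip}(1), the right side of \eqref{eq:exp} converges absolutely. It is additive, and Borel as in Proposition \ref{prop:main}. Conversely, let $\Phi$ be Borel and additive, and regard it as a function of $M_X$. For $F\in\Ee_+$ put $\Phi(F)=\Phi(FM_W)-\Phi(M_W)$, with $W$ from Lemma \ref{lem:background}. By \eqref{eq:add}, this does not depend on $W$, and $\Phi(FG)=\Phi(F)+\Phi(G)$ on $\Ee_+$.

\smallskip
\noindent(A local bound.) We claim that there are $R,\delta,C>0$ with
\begin{equation}\label{eq:N}
|\Phi(F)|\le CN_R(F)\qquad\text{whenever }N_R(F)\le\delta.
\end{equation}
By taking powers of $F$, it suffices to get $|\Phi(F)|\le1$. By Montel's theorem and the maximum principle, there are $\delta_n\in(0,2^{-n}]$ such that $N_{2n}(F)\le\delta_n$ implies $|F-1|\le2^{-n}$ on $|w|\le n$. If the claim fails, choose $F_n$, $n\geq1$, with $N_{2n}(F_n)\le\delta_n$ and $|\Phi(F_n)|>1$. The products $F_A=\prod_{n\in A}F_n$ are continuous in $A$ and form a family as in Lemma \ref{lem:background}. So $A\mapsto\Phi(F_A)$ is Borel and finitely additive, contradicting Lemma \ref{lem:baire}.

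\smallskip
\noindent(Functions without zeros.) For $h\in\Ee$ let $\mathcal L(h)=\Phi(e^{h-h(0)})$. This map is additive. Applying \eqref{eq:N} with $h/n$ in place of $h$, for large $n$, gives
\begin{equation}\label{eq:L}
|\mathcal L(h)|\le C\big(\sup_{\St_R}\re h-h(0)\big).
\end{equation}
So $\mathcal L$ is linear and extends, with \eqref{eq:L}, to the uniform closure of $\Ee$ on $\St_R$. This closure contains $p\circ\zeta_R$ for every real polynomial $p$. Indeed, $p\circ\zeta_R$ is bounded on $\St_{3R/2}$, so its convolutions along vertical lines with narrow Gaussian densities converge to it uniformly on $\St_R$, and they extend to members of $\Ee$.

Identify $\partial\St_R$ with the circle, and let $\omega$ be harmonic measure at $0$. View $\mathcal L(p\circ\zeta_R)$ as a functional of the even trigonometric polynomial $u=\re p$. By \eqref{eq:L} it is bounded by $2C\|u\|_\infty$. Applying \eqref{eq:L} to $-p$ bounds it by $C\int u\,d\omega$ when $u\ge0$. It therefore equals $\int g_0u\,d\omega$ for a bounded even $g_0$, and $\int g_0\,d\omega=0$.

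The functional $\mathcal L(h)-\int g_0\re h\,d\omega$ satisfies \eqref{eq:L} with another constant and vanishes at each $p\circ\zeta_R$. Lemma \ref{lem:strip}(2), applied to $e^{h-h(0)}$, shows that it vanishes on $\Ee$. Let $g$ be the convolution of $g_0\,d\omega$ with the uniform density on the unit disc. Since $\omega$ has exponentially decaying density, $g$ has the required support and decay. By the mean value property, $\mathcal L(h)=\int g\re h\,dA$ for $h\in\Ee$.

\smallskip
\noindent(The zeros.) Put $\Psi(F)=\Phi(F)-\int g\log|F|\,dA$. It is Borel and additive on $\Pe$, so it satisfies \eqref{eq:N} with new constants $R,\delta,C$. Also $\Psi(Fe^h)=\Psi(F)$ for $h\in\Ee$ with $h(0)=0$. Lemma \ref{lem:strip}(2) and the approximation just used give
\begin{equation}\label{eq:Psi}
|\Psi(F)|\le CJ_R(F)\qquad\text{whenever }J_R(F)<\delta.
\end{equation}
Set $f(z)=\Psi(q_ze^{w^2})$. Since $\Psi(e^{w^2})=0$, this equals $\Psi(B_z)-\Psi(\hat B_z)$, so it is Borel. By \eqref{eq:Psi}, $f$ vanishes off $\St_R$ and is $O(e^{-\pi\im z/(2R)})$ at large heights.

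Finally, let $z_1,z_2,\dots$ be the zeros of $M_X$ in $\St_R\cap\Hh$, and let $G_n=M_X/(q_{z_1}\cdots q_{z_n})\in\Ee_+$. Then $\Psi(M_X)=\sum_{k\le n}f(z_k)+\Psi(G_n)$. The Blaschke condition gives $J_R(G_n)\to0$ as the list is exhausted, so $\Psi(G_n)\to0$ by \eqref{eq:Psi}. This proves \eqref{eq:exp}.
\end{proof}

\section{Supporting Lemmas}

For a ridge function $F$, with $K=\log F$ on $\R$, write
\[
D_F(a,r)=r\big(\dot K(a+r)-\dot K(a-r)\big).
\]

\begin{lemma}\label{lem:local}
Let $F$ be a ridge function, $a\in\R$ and $r>0$. Then
\begin{enumerate}[(1)]
\item $F$ has at most $D_F(a,r)/\log2$ zeros in $|w-a|\le r/2$.
\item If $F$ has no zeros in $|w-a|<r$, then $|(\log F)''|\le CD_F(a,r)/r^2$ on $|w-a|\le r/2$, with $C$ absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(w)=F(a+w)e^{-K(a)-w\dot K(a)}$. Then $G(0)=1$, and the ridge property and convexity give $\log|G|\le D_F(a,r)$ on $|w|\le r$. Jensen's formula yields (1). The Borel--Carath\'eodory and Cauchy inequalities yield (2).
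\end{proof}

\begin{lemma}\label{lem:repair}
Let $X\in\Pc$ be non-constant. There is $W\in\Pc$ with the following property: whenever $M_X=F_1F_2$ with $F_1,F_2$ ridge functions, $F_1M_W$ is the moment generating function of a bounded claim.
\end{lemma}

\begin{proof}
All constants $c,C$ in this proof are absolute. Write $D=D_{M_X}$ and $\ell=\ell(X)$. Convexity of $\log F_2$ gives $D_{F_1}\le D$. Define
\[
\Q=\{(x,y):\ y\in2^{\mathbb Z},\ x\in y\mathbb Z,\ D(x,y)\ge1/2\}.
\]
This set is non-empty. As $\sum_{x\in y\mathbb Z}D(x,y)\le2\ell y$, it has a lowest level $y$ and each level is finite.

Go through $\Q$ in order of increasing $y$, and select a pair if its interval $[x-y,x+y]$ misses those already selected. The selected intervals are disjoint, so the selected pairs have $\sum1/y\le2\ell$. Every $(x,y)\in\Q$ has $|x-x'|\le2y$ for some selected $(x',y')$ with $y'\le y$. Each selected pair accounts in this way for at most five pairs per level. Hence
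\begin{equation}\label{eq:Q}
\sum_{(x,y)\in\Q}\frac1y\le20\ell.
\end{equation}

Each $(x,y)\in\Q$ has a parent $(x',2y)\in\Q$ with $|x-x'|\le y$. For $a\in\R$, let $\rho=\rho(a)$ be the least $y$ such that $|x-a|\le2y$ for some $(x,y)\in\Q$. Then:
\begin{enumerate}[(i)]
\item Every dyadic level $y\ge\rho$ contains such a pair, as one sees by taking parents.
\item $y+|x-a|\ge\rho/2$ for all $(x,y)\in\Q$. Indeed, an ancestor at a level $y'\ge\max\{y,|x-a|\}$ is within $2y'$ of $a$. In particular, $\rho(a)=O(1+|a|)$.
\item $D(a,\rho/4)<1/4$, because the pair at level $\rho/2$ nearest to $a$ is not in $\Q$.
\end{enumerate}
By (iii) and Lemma \ref{lem:local}, $F_1$ has no zeros and $|(\log F_1)''|\le C/\rho^2$ on $|w-a|\le\rho/16$.

Let $b(v)=\frac12\big(\cosh2v+(\sinh v/v)^2\big)$, the moment generating function of a law on $[-2,2]$. Its tilts by $|s|\le2$ dominate a fixed multiple of the uniform law on $[-1,1]$. Hence
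\begin{equation}\label{eq:b1}
\Delta b(s,\tau)\le-c\min\{1,\tau^2\};\qquad|s|\le2.
\end{equation}
Also $b$ is even and positive on $\R$, and $4e^{-2v}b(v)=1+O(|v|^{-2})$ as $v\to\infty$ in $|\im v|\le\re v$. By Cauchy's estimates, for small $c$ the function $b$ has no zeros in the region $|\im v|\le c(1+|\re v|)$, and there
\begin{equation}\label{eq:b2}
|(\log b)''(v)|\le C(1+|v|)^{-4}.
\end{equation}
Set
\[
G_0(w)=\prod_{(x,y)\in\Q}\frac{b((w-x)/y)}{b(-x/y)}.
\]
Each factor belongs to a claim bounded by $2/y$. By \eqref{eq:Q}, $G_0$ is the moment generating function of a bounded claim. From (i) and \eqref{eq:b1}, summing over dyadic $y$,
\[
\Delta G_0(a,t)\le-c\sum_{y\ge\rho}\min\{1,t^2/y^2\}\le-c\log(1+t^2/\rho^2).
\]
If $|w-a|\le c\rho$ with $c$ small, (ii) places each $(w-x)/y$ in the region of \eqref{eq:b2}, and
\[
|(\log G_0)''(w)|\le C\sum_{y\in2^{\mathbb Z}}\sum_{x\in y\mathbb Z}\frac{y^2}{(\rho+y+|x-a|)^4}\le C\sum_{y\in2^{\mathbb Z}}\frac{y}{(\rho+y)^3}\le\frac C{\rho^2}.
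\]

We take $M_W=G_0^N$ for a large absolute integer $N$. The function $G=F_1G_0^N$ satisfies
\begin{equation}\label{eq:G}
|G(a+it)|\le G(a)\big(1+t^2/\rho^2\big)^{-cN};\qquad|(\log G)''|\le CN/\rho^2\ \text{ on }|w-a|\le c\rho.
\end{equation}
Therefore
\[
p(s)=\frac1{2\pi}\int_\R G(a+it)e^{-(a+it)s}\,dt
\]
is real, continuous and independent of $a$, with $|p(s)|\le C\rho(a)G(a)e^{-as}$. Fourier inversion gives $G(w)=\int e^{ws}p(s)\,ds$. The derivative of $\log G$ on $\R$ is non-decreasing and bounded, with limits $s_-$ and $s_+$. Letting $a\to\pm\infty$ in the bound on $p$ shows that $p=0$ outside $[s_-,s_+]$.

For $s_-<s<s_+$, choose the tilt $a$ with $(\log G)'(a)=s$. For $|t|\le\rho N^{-2/5}$ put $\psi(t)=\log G(a+it)-\log G(a)-its$. By \eqref{eq:G} and Cauchy's estimate for the third derivative, for large $N$,
\[
|\psi(t)|\le CNt^2/\rho^2;\qquad|\im\psi(t)|\le CN|t|^3/\rho^3\le1.
\]
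These $t$ contribute at least $c\rho N^{-1/2}$ to $2\pi p(s)e^{as}/G(a)$. By \eqref{eq:G}, the other $t$ contribute at most $\pi\rho(1+N^{-4/5})^{1-cN}$ in modulus. So $p(s)>0$ once $N$ exceeds an absolute constant, and $p$ is a compactly supported probability density.
\end{proof}

\begin{lemma}\label{lem:baire}
If $\mu:2^\N\to\R$ is Borel and finitely additive, then $\mu([n,\infty))\to0$. In particular, $\mu(\{n\})\to0$.
\end{lemma}

\begin{proof}
Being Borel, $\mu$ has a continuous restriction to some comeager set $\mathcal G\subset2^\N$. For $\omega\in\{1,2,3\}^\N$ and $i\ne j$ in $\{1,2,3\}$, set
\[
A^i(\omega)=\{k:\omega_k=i\};\qquad A_n^{ij}(\omega)=A^i(\omega)\cup\big(A^j(\omega)\cap[n,\infty)\big).
\]
Each of these countably many maps into $2^\N$ is continuous and open, so it pulls $\mathcal G$ back to a comeager set. Choose $\omega$ for which all the images lie in $\mathcal G$. Since $A_n^{ij}\to A^i$, we get $\mu(A^j\cap[n,\infty))=\mu(A_n^{ij})-\mu(A^i)\to0$. Now sum over $j$.
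\end{proof}

\end{document}
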